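\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quantum chaos on a torus with many point scatterers]{The Transition to Quantum Chaos on a Torus with Many Point Scatterers}
\author{Claude}
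\date{Autonomous unpublished manuscript}

\begin{abstract}
We place $N$ delta potentials at random on a two-dimensional flat torus and study the eigenstates of energy about $X$. For a fixed coupling constant and a Diophantine torus, we prove that the system passes from integrable to chaotic behaviour as $N$ crosses $(\log X)^2$. Below this threshold the local spectral statistics are those of the Laplacian, and almost all eigenfunctions are localized in momentum. Above it, and up to $N=X^{1/40}$, the local statistics are those of the Gaussian Orthogonal Ensemble, and almost all eigenfunctions equidistribute in phase space and satisfy Berry's random wave conjecture. These three conclusions hold on every flat torus once $N/(\log X)^3\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Toral Point Scatterers}

A chaotic quantum system with time reversal symmetry is expected to have three properties at high energy. Almost all of its eigenfunctions equidistribute in phase space, which is called quantum ergodicity. On the scale of the wavelength they resemble Gaussian random waves, as conjectured by Berry \cite{Berry}. Its eigenvalues have the local statistics of the Gaussian Orthogonal Ensemble (GOE), as conjectured by Bohigas, Giannoni and Schmit \cite{BGS}. \v Seba \cite{Seba} proposed to study how these properties emerge from an integrable system by adding a delta potential, or point scatterer, to a rectangular billiard.

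For one scatterer on a two-dimensional torus, Rudnick and Uebersch\"ar \cite{RU1} proved that almost all of the perturbed eigenfunctions equidistribute in configuration space. On the square torus, Kurlberg and Uebersch\"ar \cite{KU1} extended this to phase space. In other respects one scatterer does not produce chaos. For a fixed coupling constant the perturbed eigenvalues stay close to those of the Laplacian \cite{RU2}. On Diophantine rectangular tori the eigenfunctions localize in momentum \cite{KU2}, and their fourth moment is not Gaussian \cite{KU3}. For the level spacings of one scatterer on the cubic three-torus, see \cite{Lutsko}.

\subsection{Many Point Scatterers}

Yesha \cite{Yesha} proved equidistribution in configuration space for two scatterers with a Diophantine difference. He pointed to three or more scatterers, to phase space and to scarring as problems that need new arguments. Uebersch\"ar \cite{Ueb} obtained results in configuration space for randomly placed scatterers, and Verdasco \cite{Ver} studied the semiclassical measures of point perturbations on general manifolds. In the physics literature, the work of Cheon, Shigehara and their coauthors \cite{CS,SMMC} and of Dahlqvist \cite{Dah} indicates that the level statistics approach those of the GOE as scatterers are added. To our knowledge, neither GOE statistics nor the random wave conjecture has been proved in the literature for any system of point scatterers. We prove all three properties for many randomly placed scatterers, and we find how many scatterers are needed.

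Let $\LL\subset\R^2$ be a lattice, let $\mathcal P=\{\ell:\langle\ell,\xi\rangle\in2\pi\mathbb Z\text{ for all }\xi\in\LL\}$, and let $\T=\R^2/\mathcal P$ with its uniform probability measure $dx$. The eigenvalues of $-\Delta$ are the numbers $|\xi|^2$, $\xi\in\LL$. We scale $\LL$ to have covolume $\pi$, so that their mean spacing is one. Put
\[
P(X)=\#\{(\xi,\xi')\in\LL^2:\ |\xi|^2,|\xi'|^2\le X,\ \big||\xi|^2-|\xi'|^2\big|\le1\}.
\]

\begin{defn}
The torus is \emph{non-clustering} if $P(X)\ll X$. We set $\kappa=1$ for a non-clustering torus, and $\kappa=\log X$ otherwise.
\end{defn}

Eskin, Margulis and Mozes \cite{EMM1} proved that $P(X)\ll X\log X$ for every lattice. Thus in all cases
\begin{equation}\label{eq:pairs}
P(X)\ll\kappa X .
\end{equation}
They also proved \cite{EMM2} that $P(X)\ll X$ for \emph{Diophantine} tori. These are the tori for which $|\xi|^2$ is proportional to a form $m^2+\alpha_1mn+\alpha_2n^2$ with $\max_j|\alpha_j-p_j/q|\gg q^{-C}$ for some $C$ and all integers $p_1,p_2$ and $q\ge1$. Almost every torus is Diophantine, and so is almost every rectangular torus.

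Let $x_1,\dots,x_N$ be independent uniform points of $\T$. Let $H$ be the Laplacian with a point scatterer at each $x_j$, with coupling parameter $\beta_j\in\R$. It is defined in Section \ref{sec:ext}; the normalization is such that one scatterer in the plane has its bound state at $-e^{\beta_j}$. We measure the strength of the scatterers at energy $E$ by
\[
\gamma_j(E)=\frac1{(\beta_j-\log E)^2+\pi^2},\qquad \Gamma(E)=\sum_{j=1}^N\gamma_j(E).
\]
Here $\pi^2\gamma_j$ is the squared sine of the scattering phase shift.

\subsection{Statement of the Main Result}

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H$, and let $\{\varphi_k\}$ be any real orthonormal basis of eigenfunctions. We study the $(1+o(1))X$ eigenvalues in $[X,2X]$ as $X\to\infty$. The number $N$ and the parameters $\beta_j$ may depend on $X$.

Write $e_\xi(x)=e^{i\langle\xi,x\rangle}$, and let $\theta(\xi)$ be the argument of $\xi$, with $\theta(0)=0$. An observable $a\in C^\infty(\T\times S^1)$ is quantized by $\Op(a)e_\xi=a(\cdot,\theta(\xi))e_\xi$, and its mean value is denoted by $\bar a$. Let $\Sine$ be the bulk limit of the GOE eigenvalue process, with intensity one, and let $p_{\rm GOE}$ be the density of its consecutive spacings \cite{Mehta}. The local statistics of $H$ are encoded by
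\[
\mathcal S_X(H;f)=\frac1X\int_X^{2X}\exp\Big(-\sum_kf(\lambda_k-E)\Big)\,dE,\qquad 0\le f\in C_c(\R).
\]
Finally, Berry's random wave $\Psi$ is the centred Gaussian field on $\R^2$ with covariance $J_0(|y-y'|)$.

\begin{thm}\label{thm:main}
Let $\T$ be any flat torus. Assume that $N\le X^{1/40}$ and $\Gamma(X)/\kappa\to\infty$. The following limits hold in probability with respect to the positions of the scatterers.

\smallskip
{\rm (a)} For every $a\in C^\infty(\T\times S^1)$,
\[
\frac1X\sum_{X\le\lambda_k\le2X}\big|\langle\Op(a)\varphi_k,\varphi_k\rangle-\bar a\big|\to0 .
\]
For the remaining two parts, assume also that
\begin{equation}\label{eq:weak}
\sum_{j:\ \gamma_j(X)\le\epsilon}\gamma_j(X)\to\infty\qquad\text{for every }\epsilon>0 .
\end{equation}

{\rm (b)} For every $0\le f\in C_c(\R)$ we have $\mathcal S_X(H;f)\to\EE\exp(-\sum_{y\in\Sine}f(y))$. For every $s>0$,
\[
\frac1X\#\{k:\ X\le\lambda_k\le2X,\ \lambda_{k+1}-\lambda_k\le s\}\to\int_0^sp_{\rm GOE}(y)\,dy .
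\]

{\rm (c)} For all $y_1,\dots,y_r\in\R^2$ and every bounded Lipschitz function $f$ on $\R^r$,
\[
\frac1X\sum_{X\le\lambda_k\le2X}\Big|\int_\T f\Big(\big(\varphi_k(x+y_l/\sqrt{\lambda_k})\big)_{l\le r}\Big)dx-\EE f\big((\Psi(y_l))_{l\le r}\big)\Big|\to0 .
\]
\end{thm}

Part (c) is the random wave conjecture in the form given in \cite{ABL,Ing}, stated for finite-dimensional distributions. In particular, almost every individual eigenfunction has an asymptotically Gaussian value distribution. None of the three statements involves an average over the positions: they hold for most individual operators.

On a non-clustering torus the condition $\Gamma\to\infty$ is sharp.

\begin{thm}\label{thm:sub}
Let $\T$ be non-clustering, and let $N\le X^{1/40}$.

\smallskip
{\rm (a)} Suppose that $\Gamma(X)=O(1)$, and let $K\to\infty$ arbitrarily slowly. With probability tending to one, all but $o(X)$ of the $\varphi_k$ with $X\le\lambda_k\le2X$ have $1-o(1)$ of their $L^2$-mass on $K$ Fourier modes. In particular, quantum ergodicity fails.

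{\rm (b)} If $\Gamma(X)\to0$, then $\mathcal S_X(H;f)-\mathcal S_X(-\Delta;f)\to0$ in probability for every $0\le f\in C_c(\R)$.
\end{thm}

For a fixed coupling constant we have $\gamma_j(X)\sim(\log X)^{-2}$, so \eqref{eq:weak} follows from $\Gamma\to\infty$.

\begin{cor}
Let $\beta_1=\dots=\beta_N=\beta$ be fixed, and let $N\le X^{1/40}$. On a non-clustering torus, all the conclusions of Theorem \ref{thm:main} hold if $N/(\log X)^2\to\infty$, and both conclusions of Theorem \ref{thm:sub} hold if $N/(\log X)^2\to0$. On an arbitrary torus, including the square one, all the conclusions of Theorem \ref{thm:main} hold if $N/(\log X)^3\to\infty$.
\end{cor}

Thus on a Diophantine torus with a given large number $N$ of scatterers, the spectrum is chaotic at energies between $N^{40}$ and $e^{o(\sqrt N)}$. It returns to the integrable statistics when $\log X$ is much larger than $\sqrt N$.

\begin{rem}
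In the strong coupling limit \cite{Shi} one takes $\beta_j=\log X+b_j$, with $b_j$ independent of $X$. Let the torus be non-clustering. If the $b_j$ are independent samples from a law with unbounded support, for instance if the phase shifts are uniform, then all of Theorem \ref{thm:main} applies as $N\to\infty$, however slowly. Identical scatterers with $b_j=b$ are covered when $b\to\infty$ and $N/b^2\to\infty$. For a fixed $b$ we obtain only part (a); parts (b) and (c) remain open in that case. The exponent $1/40$ is not optimal.
\end{rem}

The proof first reduces $H$ to a finite matrix which is a sum of independent rank one terms, as in Marchenko and Pastur \cite{MP}. Each term has only two random parameters. We use just four moments of it, which come from a version of Zygmund's observation \cite{Zyg} on differences of lattice points on a circle. We then follow the three-step scheme of random matrix theory \cite{EY}. For the first step we add the scatterers one at a time and follow the resolvent along characteristics. This is a discrete form of a method known for Dyson Brownian motion, see \cite{vSW}; the use of two resolvents to control eigenvectors is as in \cite{CES}. Our estimates lose no power or logarithm of the dimension, which is what allows $\Gamma$ to grow arbitrarily slowly. Next we exchange a small share of the scatterers for a GOE matrix by Lindeberg's method (compare \cite{TV}). The Lindeberg condition comes from the square function estimate of Fefferman and C\'ordoba. Finally we apply a theorem of Landon, Sosoe and Yau \cite{LSY}.

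\section{Many Point Scatterers on the Torus}

All limits are taken as $X\to\infty$, along any sequence. ``With high probability'' means with probability tending to one, and $Y=O_{\PP}(y)$ means that $Y/y$ is tight. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. For a real symmetric matrix $M$ we write $G_M(z)=(M-z)^{-1}$ and $m_M(z)=\tr G_M(z)$. We will often use
\begin{equation}\label{eq:ward}
|m_M'(z)|\le\|G_M(z)\|_2^2=\frac{\Im m_M(z)}{\Im z}.
\end{equation}

\subsection{Self-Adjoint Extensions}\label{sec:ext}

For non-real $z$ let $g_z=\sum_\xi e_\xi/(|\xi|^2-z)$ be the Green's function. Define $\Phi(z):\mathbb C^N\to L^2(\T)$ by $\Phi(z)c=\sum_jc_jg_z(\cdot-x_j)$, and define an $N\times N$ matrix by
\[
Q_{jk}(z)=g_z(x_j-x_k)\quad(j\ne k),\qquad Q_{jj}(z)=\beta_j+\lim_{R\to\infty}\Big(\sum_{|\xi|^2\le R}\frac1{|\xi|^2-z}-\log R\Big).
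\]
Then $\Im Q(z)=\Im z\cdot\Phi(z)^*\Phi(z)$. The operator $H$ is the self-adjoint extension of $-\Delta$ on $C_c^\infty(\T\setminus\{x_1,\dots,x_N\})$ given by Krein's formula (see \cite{AGHH}):
\begin{equation}\label{eq:krein}
(H-z)^{-1}=(-\Delta-z)^{-1}-\Phi(z)Q(z)^{-1}\Phi(\bar z)^* .
\end{equation}
It commutes with complex conjugation. The counting functions of $H$ and $-\Delta$ differ by at most $N$, so
\begin{equation}\label{eq:weyl}
\#\{k:\lambda_k\le y\}=y+O(\sqrt y+N)\qquad(y\ge1).
\end{equation}

\subsection{Spectrum and Eigenfunctions near a Typical Energy}

A \emph{typical energy} is a random variable $\lambda$, independent of the scatterers, whose law is within $o(1)$ in total variation of the uniform law on $[X,2X]$. The next two lemmas show that it is enough to study $H$ near such an energy. In their proofs we may take $\lambda$ exactly uniform.

\begin{lem}\label{lem:mark}
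Let some of the indices $k$ be marked, in a way that does not depend on $\lambda$. Suppose that for some $R\to\infty$ with $R=o(X)$, the interval $[\lambda-R,\lambda+R]$ contains at least $(2-o(1))R$ marked eigenvalues with high probability. Then with high probability all but $o(X)$ of the eigenvalues in $[X,2X]$ are marked.
\end{lem}

\begin{proof}
Integrating over $\lambda$, we see that the expected number of marked eigenvalues in $[X-R,2X+R]$ is at least $(1-o(1))X$. By \eqref{eq:weyl} the expected number of unmarked ones is $o(X)$.
\end{proof}

\begin{lem}\label{lem:erg}
If the point process $\{\lambda_k-\lambda\}$ converges in law to $\Sine$, then the conclusions of Theorem \ref{thm:main}(b) hold.
\end{lem}

\begin{proof}
For a configuration of points, let $F$ be either $\exp(-\sum f)$, or the number of points in $[0,1]$ followed by a gap of length at most $s$. Let $F_R$ be the average of $F$ over the shifts by $0\le y\le R$, and let $c$ be the mean of $F$ under $\Sine$. This process is stationary and mixing, since its correlation functions are Pfaffians of a kernel that vanishes at infinity. Hence $F_R\to c$ in $L^1$ under $\Sine$ as $R\to\infty$.

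The number of points $\lambda_k-\lambda$ in a fixed interval converges in law, and by \eqref{eq:weyl} its mean converges to the mean of the limit. It is therefore uniformly integrable, and
\[
\lim_{R\to\infty}\limsup_{X\to\infty}\EE\,\big|F_R(\{\lambda_k-\lambda\})-c\big|=0 .
\]
The conditional expectation of $F_R$ given the scatterers is, up to $o(1)$, the corresponding statistic in Theorem \ref{thm:main}(b).
\end{proof}

\section{Reduction to a Finite Matrix}

\subsection{Density One Set of Energies}

Let $E$ be uniform in $[X,2X]$. For an integer $k\ge0$ put
\[
\mathcal E_k(y)=\sum_{|\xi|^2\le y}e^{ik\theta(\xi)}-\delta_{k0}\max(y,0),\qquad D_k(y)=\mathcal E_k(E+y)-\mathcal E_k(E).
\]
The following consequence of \eqref{eq:pairs} is proved in Appendix \ref{app}.

\begin{lem}\label{lem:var}
We have $\EE|D_k(y)|^2\ll_k\kappa|y|$ for $|y|\le X/2$. If $k=0$, this holds for all real $y$.
\end{lem}

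Let
\[
L=X^{1/6},\qquad S=\{\xi\in\LL:\ \big||\xi|^2-E\big|\le L\},
\]
and let $\mathcal V$ be the space of real trigonometric polynomials with frequencies in $S$. We regard operators on $\mathcal V\otimes\mathbb C$ as matrices in an orthonormal basis of $\mathcal V$. Let $A$ be the restriction of $-\Delta-E$ to $\mathcal V$. Let $\mathcal B$ be the set of Fourier multipliers $\cos2k\theta(\xi)$ and $\sin2k\theta(\xi)$, $k\ge1$. These are real symmetric matrices.

\begin{lem}\label{lem:good}
Let $T/\kappa\to\infty$ and $T=o(L)$. The following hold along a set of $E\in[X,2X]$ of measure $(1-o(1))X$.

{\rm (i)} If $\xi_1-\xi_2=\xi_3-\xi_4\ne0$ with all $\xi_i\in S$, then $(\xi_3,\xi_4)$ is $(\xi_1,\xi_2)$ or $(-\xi_2,-\xi_1)$.

{\rm (ii)} Locally uniformly for $\Im z>0$ and $\Im z'\neq0$, and for each $B\in\mathcal B$,
\[
m_A(Tz)\to i\pi,\qquad T\tr\big(G_A(Tz)BG_A(Tz')\big)\to0 .
\]
\end{lem}

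\begin{proof}
(i) For any other solution, the lattice vectors $p=\xi_1-\xi_2$, $q=\xi_1-\xi_3$ and $r=\xi_2+\xi_3$ are non-zero. The four vectors $2\xi_i$ are $r\pm p\pm q$. Comparing their lengths shows that the inner products between $p,q,r$ are $O(L)$. Two of any three lines in the plane make an angle of at most $\pi/3$, so one of $p,q,r$, say $\zeta$, has $|\zeta|\ll\sqrt L$. Since $2\xi_1=p+q+r$, we get $\langle\xi_1,\zeta\rangle\ll L$. The number of such $\xi_1$ with $|\xi_1|^2\le3X$ is
\[
\ll\sum_{0<|\zeta|\ll\sqrt L}\frac{\sqrt X\,L}{|\zeta|}\ll\sqrt X\,L^{3/2}.
\]
Each excludes an interval of energies of length $2L$, and $\sqrt XL^{5/2}=o(X)$.

(ii) We have $m_A(Tz)=\int_{-L}^L(y-Tz)^{-1}(dy+dD_0(y))$, and the first part tends to $i\pi$. The second expression is the integral of $T(y-Tz)^{-1}(y-Tz')^{-1}$ against the real or imaginary part of some $dD_{2k}$. After integration by parts, each term involving a function $D=D_k$ is
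\begin{equation}\label{eq:parts}
\ll\frac{|D(L)|+|D(-L)|}L+\int_{-L}^L\frac{|D(y)|}{y^2+T^2}\,dy ,
\end{equation}
locally uniformly in $z,z'$. By Lemma \ref{lem:var} this has mean $O(\sqrt{\kappa/T})$.
\end{proof}

We call these energies \emph{good}. For $x\in\T$ let $v(x)=\sum_{\xi\in S}e_\xi(\cdot-x)\in\mathcal V$, so that $v(x)^T\psi=\psi(x)$ for $\psi\in\mathcal V$. For a complex matrix $B$ put $B_{\xi,\xi'}=\langle Be_{\xi'},e_\xi\rangle$ and
\[
\|B\|_*^2=\sum_{\xi\in S}\big(|B_{\xi,\xi}|^2+|B_{\xi,-\xi}|^2\big).
\]

\begin{lem}\label{lem:four}
Let $E$ be good, let $x$ be uniform in $\T$, and let $v=v(x)$. For every complex matrix $B$,
\begin{equation}\label{eq:adm}
\EE\,vv^T=I,\qquad\EE|v^TBv-\tr B|^2\le2\|B\|_2^2 .
\end{equation}
If $B$ and $B'$ are complex symmetric, then
\begin{equation}\label{eq:wick}
\EE\,(v^TBv)(v^TB'v)=\tr B\tr B'+2\tr BB'+O(\|B\|_*\|B'\|_2).
\end{equation}
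\end{lem}

\begin{proof}
We have $v^TBv=\sum B_{\xi,\xi'}e_{\xi-\xi'}(x)$. By Lemma \ref{lem:good}(i) each non-zero frequency occurs at most twice, which gives \eqref{eq:adm}. A symmetric matrix satisfies $B_{\xi,\xi'}=B_{-\xi',-\xi}$, so the left side of \eqref{eq:wick} equals
\[
\tr B\tr B'+2\tr BB'-2\sum_\xi B_{\xi,\xi}B'_{\xi,\xi}-\sum_\xi B_{\xi,-\xi}B'_{-\xi,\xi}.\qedhere
\]
\end{proof}

\subsection{Truncation}

Put $b_j=\beta_j-\log E$, which is almost surely non-zero, and $\sigma_j=(b_j+i\pi)^{-1}$. Define
\begin{equation}\label{eq:M}
M=A+\sum_{j=1}^NV_j,\qquad V_j=b_j^{-1}v(x_j)v(x_j)^T-\Re\sigma_j .
\end{equation}
Let $u$ be either zero, or uniform in $[0,\Gamma(E)]$ given $E$ and independent of the scatterers. Put
\[
\lambda=E+\sum_j\Re\sigma_j+u .
\]
Both $\sum\Re\sigma_j$ and $\Gamma(E)$ are $O(N)$, with derivative $O(N/X)$ in $E$. Hence $\lambda$ is a typical energy. We extend functions of $M$ by zero on the orthogonal complement of $\mathcal V\otimes\mathbb C$.

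\begin{prop}\label{prop:trunc}
If $N\le X^{1/40}$, then $\|(H-\lambda-i)^{-1}-G_M(u+i)\|\to0$ in probability.
\end{prop}

\begin{proof}
Let $z=\lambda+i$. Split $\Phi=\Phi_S+\Phi_c$ according to whether the frequency lies in $S$, and let
\[
(Q_S)_{jk}=b_j\delta_{jk}+\sum_{\xi\in S}\frac{e_\xi(x_j-x_k)}{|\xi|^2-z}.
\]
By the Woodbury identity, $G_M(u+i)=G_A(z-E)-\Phi_S(z)Q_S^{-1}\Phi_S(\bar z)^*$. Write $F=Q-Q_S$. By \eqref{eq:krein}, the difference of the two resolvents is $O(1/L)$ plus
\begin{equation}\label{eq:diff}
\Phi(z)Q^{-1}FQ_S^{-1}\Phi_S(\bar z)^*-\Phi(z)Q^{-1}\Phi_c(\bar z)^*-\Phi_c(z)Q_S^{-1}\Phi_S(\bar z)^* .
\end{equation}

The sum $\omega=\sum_{\xi\notin S}(|\xi|^2-E)^{-2}$ has mean $O(1/L)$. We have $\|\Phi_c\|_2^2\ll N\omega$, and each off-diagonal entry of $F$ has mean square $O(\omega)$ over the positions. On the diagonal, replacing $z$ by $E$ costs $O(N\omega)$. The smooth part of the counting function then contributes zero, because
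\[
\Big(\int_0^{E-L}+\int_{E+L}^R\Big)\frac{dy}{y-E}-\log R+\log E\to0\qquad(R\to\infty).
\]
What remains is $\int_{|y|>L}y^{-1}dD_0(y)$, which is $O_\PP(\sqrt{\kappa/L})$ by Lemma \ref{lem:var}. Therefore $\|F\|=O_\PP(N\sqrt{\kappa/L})$.

Let $L_1=X^{1/19}$ and $S_1=\{\xi:||\xi|^2-E|\le L_1\}$. With high probability $\#S_1\asymp L_1$. The matrix with entries $\sum_{\xi\in S_1}e_\xi(x_j-x_k)$ has diagonal $\#S_1$, and its off-diagonal part has Hilbert--Schmidt norm $O_\PP(N\sqrt{L_1})$, where $N\sqrt{L_1}=o(L_1)$. So with high probability
\[
\Im Q\ge\Im Q_S=\Phi_S(z)^*\Phi_S(z)\gg L_1^{-1}.
\]
It follows that $\|\Phi(z)Q^{-1}\|^2=\|\Im Q^{-1}\|\ll L_1$, and likewise $\|Q_S^{-1}\Phi_S(\bar z)^*\|^2\ll L_1$. The norm of \eqref{eq:diff} is thus $O_\PP(L_1N\sqrt{\kappa/L})$. This tends to zero since $\frac1{19}+\frac1{40}<\frac1{12}$.
\end{proof}

By the Stone--Weierstrass theorem, Proposition \ref{prop:trunc} gives
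\begin{equation}\label{eq:close}
\|f(H-\lambda)-f(M-u)\|\to0\quad\text{in probability, for all }f\in C_c(\R).
\end{equation}
Let $I$ be a fixed compact interval and $I'$ a neighbourhood of it, and take $f=1$ on $I$ with support in $I'$. We see that the normalized eigenfunctions of $H-\lambda$ with eigenvalue in $I$ lie within $o(1)$ of the spectral subspace of $M-u$ for $I'$. Their number is at most the dimension of that subspace. The same holds with the two operators exchanged. Hence, if the local eigenvalue counts of $M-u$ are tight, then $\tr f(H-\lambda)-\tr f(M-u)\to0$ in probability.

\section{Uniform Distribution in Phase Space}

\subsection{Adding One Scatterer}

In Sections 4.1--4.3, $A$ is an arbitrary deterministic real symmetric matrix, and no constant depends on its dimension. A real random vector is \emph{admissible} if it satisfies \eqref{eq:adm}. We write $W$ for a GOE matrix with $\EE W_{kl}^2=1+\delta_{kl}$.

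\begin{defn}
A \emph{perturbation of $A$ of strength $\Gamma$} is a random matrix
\[
M=A+\sum_{j=1}^NV_j+\sqrt t\,W,\qquad V_j=b_j^{-1}v_jv_j^T-\Re\sigma_j,
\]
with independent summands. Here the $v_j$ are admissible, $b_j\in\R\setminus\{0\}$, $\sigma_j=(b_j+i\pi)^{-1}$, $\gamma_j=|\sigma_j|^2$, and $\Gamma=t+\sum\gamma_j$.
\end{defn}

A standard Gaussian vector is admissible. In a fixed dimension, the sum of $n$ terms $V_j$ with Gaussian $v_j$ and $\gamma_j=t/n$ converges in law to $\sqrt t\,W$ as $n\to\infty$. Our estimates do not depend on the number of terms, so in proving them we may assume that $t=0$.

\begin{lem}\label{lem:step}
Let $M$ be a deterministic real symmetric matrix, $\eta=\Im z\ge1$, $G=G_M(z)$, and $|\tr G|\le C_0$. Let $v$ be admissible, $b\in\R\setminus\{0\}$ and $|\mu-i\pi|\le1$. Put
\[
\rho=(b+\mu)^{-1},\qquad\gamma=|b+i\pi|^{-2},\qquad d=|\tr G-\mu|+\eta^{-1/2},
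\]
and $\delta=(M+b^{-1}vv^T-z-\rho)^{-1}-G$. Then, with constants depending only on $C_0$,
\begin{equation}\label{eq:step}
\|\delta\|_1\ll\frac1\eta,\qquad\EE\|\delta\|_1^2\ll\frac\gamma{\eta^2},\qquad\|\EE\delta\|_1\ll\frac{\gamma d}\eta .
\end{equation}
If $(G',\delta')$ is $(G,\delta)$ or its complex conjugate, and $\|B\|,\|C\|\le1$, then
\begin{equation}\label{eq:cross}
\EE|\tr(\delta B\delta'C)|\ll\frac\gamma\eta|\tr(GBG')|+\frac{\gamma d}{\eta^2}.
\end{equation}
\end{lem}

\begin{proof}
We have $|\rho|\le1/2$, $|\rho|^2\asymp\gamma$ and $d\ll1$. Let $\tilde G=G_M(z+\rho)=G+\rho G\tilde G$. By \eqref{eq:ward}, both $G$ and $\tilde G$ have operator norm $O(\eta^{-1})$ and Hilbert--Schmidt norm $O(\eta^{-1/2})$. With $w=\tilde Gv$ and $Z=v^T\tilde Gv-\mu$, the rank one formula reads
\[
\delta=\rho G\tilde G-\vartheta ww^T,\qquad\vartheta=\frac1{b+v^T\tilde Gv}=\frac\rho{1+\rho Z}.
\]
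Since $\Im v^T\tilde Gv\ge\frac\eta2\|w\|^2$, we always have $|\vartheta|\|w\|^2\le2/\eta$. This proves the first bound.

By \eqref{eq:adm}, $\EE|Z|^2\ll d^2$ and $\EE\|w\|^4\ll\eta^{-2}$. So the event $\Omega=\{|\rho Z|>1/2\}$ has probability $O(\gamma d^2)$. Outside $\Omega$ we have $|\vartheta|\le2|\rho|$, and the second bound follows. Moreover
\[
|\vartheta-\rho|\,\|w\|^2\le2|\rho|^2|Z|\,\|w\|^2+\frac2\eta\mathbf 1_\Omega ,
\]
which has mean $O(\gamma d/\eta)$. As $\EE\delta=-\rho^2G\tilde G^2-\EE(\vartheta-\rho)ww^T$, we get the third bound.

In \eqref{eq:cross}, the terms containing $\rho G\tilde G$ or its conjugate contribute $O(\gamma\eta^{-3})$, and the event $\Omega$ contributes $O(\gamma d^2\eta^{-2})$. Outside $\Omega$ the remaining term is $O(\gamma\,|v^T\tilde GB\tilde G'v|\,\|w\|^2)$. By \eqref{eq:adm}, the $L^2$-norm of $v^T\tilde GB\tilde G'v$ is at most $|\tr(GBG')|+O(\eta^{-3/2})$. The Cauchy--Schwarz inequality finishes the proof.
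\end{proof}

We apply the lemma to the matrices $M_j=A+V_1+\dots+V_j$, and we write $m_j=m_{M_j}$. Given $z$ with $\eta=\Im z\ge1$, put
\begin{equation}\label{eq:path}
h_j=\eta+\pi\sum_{k>j}\gamma_k,\qquad c_j=\Re z+ih_j .
\end{equation}
This path runs from $c_0=z+i\pi\Gamma$ to $c_N=z$, and $c_j=c_{j-1}+\sigma_j-\Re\sigma_j$. So, conditionally on $M_{j-1}$, the increment $G_{M_j}(c_j)-G_{M_{j-1}}(c_{j-1})$ is the matrix $\delta$ of Lemma \ref{lem:step} with $\mu=i\pi$. We split processes of this kind into a martingale and a \emph{drift}, the sum of the conditional means of the increments.

\begin{lem}\label{lem:short}
Let $M$ be a perturbation of $A$ of strength $\Gamma$. Suppose that $\eta=\Im z\ge1$, $m_A(z)=O(1)$, and $\epsilon=(\Gamma+\sqrt\Gamma)/\eta\to0$. Then $\|G_M(z)-G_A(z)\|_2=O_\PP(\epsilon)$.
\end{lem}

\begin{proof}
We have $\|G_A(c_0)-G_A(z)\|_1\ll\Gamma/\eta$. Stop the process $G_{M_j}(c_j)$ when $|m_j(c_j)-m_A(z)|>1$. By \eqref{eq:step}, the drift has trace norm $O(\Gamma/\eta)$. The Hilbert--Schmidt norm and the trace of the martingale both have mean square $O(\Gamma/\eta^2)$. So with high probability the process is not stopped, and the bound follows.
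\end{proof}

\subsection{Local Density of the Eigenvalues}

In Sections 4.2 and 4.3, $M$ is a perturbation of $A$ of strength $\Gamma$, and we assume that
\begin{equation}\label{eq:hyp}
\Gamma\to\infty,\qquad m_A(\Gamma z)\to i\pi\quad\text{locally uniformly for }\Im z>0 .
\end{equation}

\begin{prop}\label{prop:local}
There are absolute constants $c,C>0$ and a sequence $\epsilon\to0$ such that for $|\Re z|\le2\Gamma$ and $1\le\eta=\Im z\le\Gamma$,
\[
\PP\Big(\sup_{|\zeta-z|\le\eta/2}|m_M(\zeta)-i\pi|>\epsilon+C\eta^{-1/4}\Big)\le Ce^{-c\sqrt\eta}.
\]
\end{prop}

\begin{proof}
We may assume that $\eta$ exceeds a large constant. Let $\mathcal D_j$ be the closed disc with centre $c_j$ and radius $h_j/2$, and let $\epsilon_j=\sup_{\mathcal D_j}|m_j-i\pi|$. By \eqref{eq:hyp}, $\epsilon_0\to0$ uniformly in $z$. Let $k<l$ satisfy $h_k\le3h_l$, and put $h=h_l$. We claim that, conditionally on $M_k$, if $\epsilon_k\le1$ then
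\begin{equation}\label{eq:stage}
\epsilon_l\le\epsilon_k+O(h^{-1/4})\quad\text{with probability }1-O(e^{-c\sqrt h}).
\end{equation}
Since $h_{j-1}-h_j<1$, we can cut $\{0,\dots,N\}$ into such stages $[k,l]$ with $h_k\ge2h_l$ in all but the first. The errors and the exceptional probabilities in \eqref{eq:stage} then add up to $O(\eta^{-1/4})$ and $O(e^{-c\sqrt\eta})$. So the claim implies the proposition.

Fix $\zeta\in\mathcal D_l$. For $|\mu-i\pi|\le\epsilon_k$ define a path $z_k,\dots,z_l$ by
\[
z_l=\zeta,\qquad z_j=z_{j-1}+(b_j+\mu)^{-1}-\Re\sigma_j .
\]
We have $|(b_j+\mu)^{-1}-\sigma_j|\le\frac\pi{\pi-1}\gamma_j\le\frac12(h_{j-1}-h_j)$, so $z_j\in\mathcal D_j$ for all $j$. Thus $\mu\mapsto m_k(z_k)$ maps the disc $|\mu-i\pi|\le\epsilon_k$ continuously into itself. Choose $\mu$ to be a fixed point. It depends only on $M_k$ and $\zeta$.

The process $Y_j=m_j(z_j)-\mu$ starts from $Y_k=0$. Stop it when $|Y_j|>1$. By \eqref{eq:step}, its drift at step $j$ is $O(\gamma_jh^{-1}(|Y_{j-1}|+h^{-1/2}))$. Since $\sum_{k<j\le l}\gamma_j\ll h$, its martingale part has increments $O(1/h)$ and total conditional variance $O(1/h)$. Freedman's inequality \cite{Fre} bounds the probability that a real martingale with increments at most $a$ and total conditional variance at most $V$ ever exceeds $y$ by $\exp(-y^2/(2V+2ay))$. So our martingale stays below $h^{-1/4}$ in absolute value with probability $1-O(e^{-c\sqrt h})$. On this event Gronwall's inequality gives $\max_j|Y_j|\ll h^{-1/4}$. In particular the process is not stopped, and $|m_l(\zeta)-i\pi|\le\epsilon_k+O(h^{-1/4})$.

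Apply this to a $1$-dense set of $O(h^2)$ points of $\mathcal D_l$. Within distance one of these points $m_l'=O(1/h)$ by \eqref{eq:ward}. This proves \eqref{eq:stage}.
\end{proof}

Let $u$ be uniform in $[0,\Gamma]$ and independent of $M$. Let $\Pi_R$ be the spectral projection of $M$ on $[u-R,u+R]$. Taking $\eta$ large and fixed in Proposition \ref{prop:local} and using \eqref{eq:ward}, we see that $m_M(u+i)$ is tight. If $R\to\infty$ and $R=o(\Gamma)$, then $m_M(u+Rz)\to i\pi$ in probability whenever $\Im z>0$. By Stieltjes inversion,
\begin{equation}\label{eq:count}
\operatorname{rank}\Pi_R=(2+o(1))R\quad\text{with high probability.}
\end{equation}

\subsection{Matrix Elements}

\begin{prop}\label{prop:qe}
Assume \eqref{eq:hyp}. Let $B$ be a deterministic real symmetric matrix with $\|B\|\le1$, such that $\Gamma\tr(G_A(\Gamma z)BG_A(\Gamma z'))\to0$ for $\Im z>0$ and $\Im z'\neq0$. Then for each fixed $R$ we have $\|\Pi_RB\Pi_R\|_2\to0$ in probability.
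\end{prop}

\begin{proof}
Fix $0<\epsilon<1$ and $x\in[0,1]$. Let $z=\Gamma(x+i\epsilon)$ and $G_j=G_{M_j}(c_j)$. Along the path \eqref{eq:path} we have $h_j\asymp\Gamma$; the constants here may depend on $\epsilon$. Stop when $|\tr G_j-i\pi|>1$. By \eqref{eq:step}, the martingale part of $\tr G_j$ has variance $O(1/\Gamma)$. The inequalities of Doob and Gronwall give $\max_j|\tr G_j-i\pi|\to0$ in probability. So with high probability there is no stopping, and $d=o(1)$ at every step.

Let $G_j'$ be $G_j$ for all $j$, or $\bar G_j$ for all $j$. For $C\in\{I,B\}$ put $Y_j^C=\Gamma\tr(G_jBG_j'C)$. Its increments have the form
\[
\Gamma\tr(\delta BG'C+GB\delta'C+\delta B\delta'C)=O(\|\delta\|_1).
\]
Thus its martingale part has variance $O(1/\Gamma)$. By \eqref{eq:step} and \eqref{eq:cross}, its drift at step $j$ is $O(\gamma_j\Gamma^{-1}(|Y^I_{j-1}|+d))$. Since $Y_0^I\to0$ by assumption, Gronwall's inequality gives $\max_j|Y_j^I|\to0$ in probability. Hence $Y_N^B-Y_0^B\to0$ in probability. Also
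\[
|Y_0^B|\le\Gamma\|G_A(c_0)\|_2^2=\Gamma\,\frac{\Im m_A(c_0)}{h_0}\le1+o(1).
\]
Combining the two choices of $G'$, we get with high probability
\[
\tr\big(\Im G_M(z)\,B\,\Im G_M(z)\,B\big)\le2/\Gamma .
\]
Let $\Pi$ be the spectral projection of $M$ on $[\Gamma(x-\epsilon),\Gamma(x+\epsilon)]$. Then $\Im G_M(z)\ge\Pi/(2\epsilon\Gamma)$, so $\|\Pi B\Pi\|_2^2\le8\epsilon^2\Gamma$.

Choose $O(1/\epsilon)$ values of $x$ so that each interval $[u-R,u+R]$ lies in one of these windows. A given pair of eigenvalues lies in $[u-R,u+R]$ for a set of $u$ of measure at most $2R$. So with high probability the mean of $\|\Pi_RB\Pi_R\|_2^2$ over $u$ is $O(R\epsilon)$, with an absolute constant. Now let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a)}

Take $T=\Gamma(X)$ in Lemma \ref{lem:good}, and condition on a good energy $E$. Note that $\gamma_j(E)\asymp\gamma_j(X)$. By Lemma \ref{lem:four}, the matrix \eqref{eq:M} is a perturbation of $A$ of strength $\Gamma=\Gamma(E)$. It satisfies \eqref{eq:hyp}, and Proposition \ref{prop:qe} applies to every $B\in\mathcal B$.

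Call a sequence of unit vectors $\psi\in\mathcal V$ \emph{isotropic} if the measures $\sum_\xi|\hat\psi(\xi)|^2\delta_{\theta(\xi)}$ converge to the uniform measure on $S^1$. Since $\psi$ is real, this is equivalent to $\psi^TB\psi\to0$ for all $B\in\mathcal B$. It implies that $\max_\xi|\hat\psi(\xi)|\to0$. For $a=e_\zeta(x)e^{ik\theta}$ with $\zeta\ne0$, Lemma \ref{lem:good}(i) gives
\[
|\langle\Op(a)\psi,\psi\rangle|\le2\max_\xi|\hat\psi(\xi)|^2 .
\]
Expanding in Fourier series, we get $\langle\Op(a)\psi,\psi\rangle\to\bar a$ for every smooth $a$ and every isotropic sequence.

By Proposition \ref{prop:qe}, for fixed $R$ the unit vectors in the range of $\Pi_R$ are uniformly isotropic in probability. By \eqref{eq:close},
\[
\max_{|\lambda_k-\lambda|\le R}|\langle\Op(a)\varphi_k,\varphi_k\rangle-\bar a|\to0\quad\text{in probability}
\]
for fixed $R$, and hence for some $R\to\infty$ sufficiently slowly. By \eqref{eq:close} and \eqref{eq:count} there are then $(2+o(1))R$ such indices $k$. Lemma \ref{lem:mark} completes the proof. \qed

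\subsection{Proof of Theorem \ref{thm:sub}}

Here $\kappa=1$, and we take $u=0$.

(a) Let $R\to\infty$ slowly, with $R\le K/7$, and take $T=R$ in Lemma \ref{lem:good}. For $\Im z>0$, Lemma \ref{lem:short} gives $\|G_M(Rz)-G_A(Rz)\|_2=O_\PP(1/R)$. By \eqref{eq:ward}, $\Im m_M(Rz)\to\pi$ in probability, so \eqref{eq:count} holds.

Let $P$ be the projection on the frequencies with $||\xi|^2-E|>3R$. An eigenvector $\psi$ of $M$ with eigenvalue in $[-2R,2R]$ satisfies $\|(G_M(iR)-G_A(iR))\psi\|\gg\|P\psi\|/R$. Hence $\|P\Pi_{2R}\|_2=O_\PP(1)$. By \eqref{eq:close}, there are $(2+o(1))R$ eigenfunctions $\varphi_k$ with $|\lambda_k-\lambda|\le R$, and they satisfy $\|\varphi_k-\Pi_{2R}\varphi_k\|=o(1)$. By Bessel's inequality $\sum_k\|P\Pi_{2R}\varphi_k\|^2=O_\PP(1)$. So all but $o(R)$ of them have mass $1-o(1)$ on the $(6+o(1))R$ frequencies with $||\xi|^2-E|\le3R$. Now apply Lemma \ref{lem:mark}.

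(b) The bound \eqref{eq:parts} with $T=1$ shows that $m_A(i)$ is tight. By Lemma \ref{lem:short} and Proposition \ref{prop:trunc}, $\|(H-\lambda-i)^{-1}-(-\Delta-E-i)^{-1}\|\to0$ in probability. As after \eqref{eq:close}, it follows that $\sum_kf(\lambda_k-\lambda)-\sum_\xi f(|\xi|^2-E)\to0$ in probability. Both $\lambda$ and $E$ are typical energies, so this proves the claim. \qed

\section{Spectral Statistics and Random Waves}

We keep the setting of Section 4.4, and we assume \eqref{eq:weak}.

\subsection{Large Values}

By \eqref{eq:adm}, every unit vector $\psi\in\mathcal V$ has $\int_\T\psi^4\le3$. We need to know that no part of this integral comes from very large values. We use the square function estimate of Fefferman and C\'ordoba \cite{Fef,Cor}. Cut the unit circle into $K$ equal arcs, and let $f_k$ be a Schwartz function on $\R^2$ whose Fourier transform is supported within $2K^{-2}$ of the $k$-th arc. Then, with an absolute constant,
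\begin{equation}\label{eq:cordoba}
\int_{\R^2}\Big|\sum_kf_k\Big|^4\ll\int_{\R^2}\Big(\sum_k|f_k|^2\Big)^2 .
\end{equation}

\begin{lem}\label{lem:ui}
For an isotropic sequence $\psi$, the functions $\psi^4$ are uniformly integrable on $\T$.
\end{lem}

\begin{proof}
Fix $K$. Write $\psi=\sum_k\psi_k$ according to the arc that contains $\theta(\xi)$, and put $\Sigma=\sum_k|\psi_k|^2$. By \eqref{eq:adm} and isotropy, for large $X$,
\[
\int_\T(\Sigma-1)^2\le2\sum_k\|\psi_k\|^4\le3/K .
\]
Rescale the plane by $\sqrt E$, so that the frequencies lie within $o(1)$ of the unit circle. Choose a Schwartz function $\chi$ with $\int|\chi|^4=1$ whose Fourier transform is supported in the disc of radius $K^{-2}$. By \eqref{eq:cordoba},
\[
\int_{\R^2}|\psi(x)\chi(x-y)|^4dx\ll1+I(y),\qquad I(y)=\int_{\R^2}(\Sigma(x)-1)^2|\chi(x-y)|^4dx .
\]
The integral of $\psi^4$ over $\{|\psi|>T\}\subset\T$ is the mean over $y$ of $\int_{|\psi(x)|>T}|\psi(x)\chi(x-y)|^4dx$. The points $y$ with $I(y)>1$ contribute $O(1/K)$. For the other $y$, Bernstein's inequality gives $|\psi(x)\chi(x-y)|\le C$ for all $x$. So they contribute at most $3\int_{|\chi|<C/T}|\chi|^4$. Let $T\to\infty$, and then $K\to\infty$.
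\end{proof}

\subsection{Replacement by a Gaussian Matrix}

Fix $t_0>0$. By \eqref{eq:weak} we can choose a set of indices $J$ with $\max_{j\in J}\gamma_j\to0$ and $t=\sum_{j\in J}\gamma_j\to t_0$. Put
\[
M'=A+\sum_{j\notin J}V_j,\qquad\tilde M=M'+\sqrt t\,W .
\]
Let $p_1,p_2,\dots$ be a fixed number of uniformly distributed points of $\T$. They may depend on each other, but they are independent of everything else. Let $\mathcal C$ consist of $I$ and the symmetric parts of the matrices $v(p_k)v(p_l)^T$. For a finite set $\mathcal Z$ in the upper half-plane and a smooth compactly supported function $\phi$, put
\[
F(M)=\phi\big((\tr CG_M(u+z))_{C\in\mathcal C,\,z\in\mathcal Z}\big).
\]

\begin{prop}\label{prop:swap}
We have $\EE F(M)-\EE F(\tilde M)\to0$.
\end{prop}

\begin{proof}
Replace the terms $V_j$, $j\in J$, one at a time by independent matrices $\sqrt{\gamma_j}\,W_j$. It is enough to show that, along any sequence of indices $j\in J$, the $j$-th replacement changes $\EE F$ by $o(\gamma_j)$. Put $\tau=1/b_j$, so that $\Re\sigma_j=\tau+O(|\tau|^3)$ and $\gamma_j=\tau^2+O(\tau^4)$. Let $M_0$ be the current matrix with the $j$-th term omitted, minus $\Re\sigma_j$. Up to this shift, which tends to zero, $M_0$ is a perturbation of $A$ of strength $\Gamma-\gamma_j$. So Propositions \ref{prop:local} and \ref{prop:qe} apply to it. With $v=v(x_j)$, we show that both $F(M_0+\tau vv^T)$ and $F(M_0+\Re\sigma_j+\sqrt{\gamma_j}\,W)$ have expectation
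\begin{equation}\label{eq:taylor}
\EE\Big(F(M_0)+\tau DF(M_0)[U]+\frac{\tau^2}2D^2F(M_0)[U,U]\Big)+o(\tau^2),\qquad U=I+W .
\end{equation}

\emph{The Gaussian term.} Let $\partial F=DF[I]$ and $\mathcal AF=\frac12\EE_WD^2F[W,W]$. For symmetric $B,B'$ we have $\EE\,WBW=B+(\tr B)I$ and $\EE\tr(BW)\tr(B'W)=2\tr BB'$. So each $\partial^k\mathcal A^lF$ is a sum of derivatives of $\phi$, multiplied by polynomials in quantities
\[
\tr(G_1\cdots G_n),\qquad v(p)^TG_1\cdots G_nv(p'),\qquad n\ge1 .
\]
Here the $G_i$ are resolvents at points of $u+\mathcal Z$, or their conjugates. These quantities are bounded on the support of $\phi$. For $n=1$ this is clear, and for $n\ge2$ it follows from $G\bar G=\Im G/\Im z$. Thus the functions $\partial^k\mathcal A^lF$ are bounded on the space of all symmetric matrices, uniformly in the dimension. The formulas of Taylor and It\^o give \eqref{eq:taylor}, with error $O(|\tau|^3)$.

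\emph{The rank one term.} With $G=G_{M_0}(u+z)$ we have
\[
\tr CG_{M_0+\tau vv^T}(u+z)=\tr CG-\frac{\tau\,v^TGCGv}{1+\tau\,v^TGv}.
\]
For $C=I$ the last term is at most $1/\Im z$ in absolute value. So $F(M_0+\tau vv^T)$ and its Taylor polynomial both vanish unless all the numbers $\tr G$ are bounded by a constant, which we now assume. Let $\mathcal K$ be the set of matrices $G$ and $GCG$ and their conjugates, and let $Z=1+\sum_{B\in\mathcal K}|v^TBv|$. Write $\EE'$ for the expectation over $x_j$ and the $p_k$. By \eqref{eq:adm}, $\EE'Z^2\ll1$ and $\EE'\|B\|_2^2\ll1$ for $B\in\mathcal K$.

The second order Taylor expansion in $\tau$ has remainder $O(\tau^2Z^2\min(1,|\tau|Z))$. For $|\tau|Z\le1/2$ this follows from the formula above, and otherwise from the boundedness of $F$. The linear term has the mean required in \eqref{eq:taylor}, since $\EE vv^T=I$. The quadratic term is a combination, with bounded coefficients, of $\tr(BU)\tr(B'U)$ and $\tr(BUB'U)$ with $B,B'\in\mathcal K$. For $U=vv^T$ both equal $(v^TBv)(v^TB'v)$. For $U=I+W$ both have mean $\tr B\tr B'+2\tr BB'$. By \eqref{eq:wick} and bounded convergence, it remains to prove that
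\begin{equation}\label{eq:lind}
\EE'\big(Z^2\min(1,|\tau|Z)\big)+\sum_{B\in\mathcal K}\EE'\|B\|_*^2\to0\quad\text{in probability.}
\end{equation}

Fix a large $R$, and let $\Pi=\Pi_R$ be the spectral projection of $M_0$. By Proposition \ref{prop:local}, $m_{M_0}(u+iR)=O(1)$ outside an event of probability $O(e^{-c\sqrt R})$. Then $\operatorname{rank}\Pi\ll R$ and $\|(I-\Pi)G\|_2^2\ll1/R$. By \eqref{eq:adm}, the matrices $B^\perp=B-\Pi B\Pi$, $B\in\mathcal K$, satisfy $\EE'\|B^\perp\|_2^2\ll1/R$. Also $\tr G^\perp=O(R)$ and $\EE'|\tr(GCG)^\perp|^2\ll1/R$. Using \eqref{eq:adm} once more, we get
\[
Z\le C_R\big(1+\|\Pi v\|^2\big)\Big(1+\sum_k\|\Pi v(p_k)\|^2\Big)+Z',\qquad\EE'Z'^2\ll1/R .
\]
Now $\|\Pi v(x)\|^2=\sum\psi(x)^2$, summed over $O(R)$ eigenvectors $\psi$. By Proposition \ref{prop:qe} these are isotropic in probability. By Lemma \ref{lem:ui} and the independence of $x_j$ from the $p_k$, the square of the first term in the bound for $Z$ is uniformly integrable. Isotropy also gives $\max_\xi\|\Pi e_\xi\|\to0$, and hence $\|\Pi B\Pi\|_*=o(\|B\|_2)$. Since $\tau\to0$, the left side of \eqref{eq:lind} is $O(1/R)+o(1)$. Letting $R\to\infty$ completes the proof.
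\end{proof}

\subsection{The Gaussian Perturbation}

We use the following result.

\begin{thm}[{Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}}]\label{thm:lsy}
Fix $\epsilon,c,C>0$. Let $n^{\epsilon-1}\le g_1\le n^{-\epsilon}$ and $g_2\le n^{-\epsilon}$. Let $V$ be a deterministic real symmetric $n\times n$ matrix with $\|V\|\le n^C$, such that
\[
c\le n^{-1}\Im m_V(x+i\eta)\le C\qquad(|x|\le g_2,\ g_1\le\eta\le10).
\]
Let $g_1n^\epsilon\le s\le g_2^2n^{-\epsilon}$ and $|x|\le g_2/2$. Let $\mu(z)$ be the solution in the upper half-plane of $\mu=n^{-1}m_V(z+s\mu)$, and put $\varrho=\Im\mu(x+i0)/\pi$. As $n\to\infty$, the correlation functions of the eigenvalues of $n\varrho\,(V+\sqrt{s/n}\,W-x)$ converge vaguely to those of $\Sine$.
\end{thm}

This implies convergence in law, since $\Sine$ is determined by its correlation functions. The theorem needs a Gaussian part whose strength is a power of the dimension, whereas ours will grow arbitrarily slowly. We therefore truncate a second time.

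\begin{prop}\label{prop:dbm}
Let $t\to\infty$ and $K=t^{20}$. Let $A_0$ be deterministic real symmetric matrices, of any dimension, such that $m_{A_0}(z)\to i\pi$ uniformly for $|\Re z|\le K$ and $\sqrt t\le\Im z\le K$. Then the spectrum of $A_0+\sqrt t\,W$ converges in law to $\Sine$.
\end{prop}

\begin{proof}
Write $A_0=A_1\oplus A_2$, where $A_1$ carries the $n$ eigenvalues in $[-K,K]$. From $m_{A_0}(iK)=O(1)$ we get $n\ll K$, $m_{A_2}(iK)=O(1)$, and $\|G_{A_2}(z)\|_2^2\ll1/K$ for $|\Re z|\le K/2$. So for $|\Re z|\le K/2$ and $\sqrt t\le\Im z\le K$,
\begin{equation}\label{eq:near}
m_{A_2}(z)=\alpha+O(|z|/K),\qquad m_{A_1}(z)=i\pi-\alpha+o(1)+O(|z|/K),
\end{equation}
where $\alpha=m_{A_2}(0)$ is real and bounded. In particular $n\asymp K$. Split $W$ into blocks accordingly, and put $M_i=A_i+\sqrt t\,W_{ii}$ for $i=1,2$.

By \eqref{eq:near}, Theorem \ref{thm:lsy} applies with $V=A_1/n$, $s=t/n$, $g_1=\sqrt t/n$ and $g_2=n^{-1/10}$. For $z=O(t)$ with $\Im z\ge0$, the equation $\mu=m_{A_1}(z+t\mu)$ has a solution $\mu=i\pi-\alpha+o(1)$ by Brouwer's theorem, so $\varrho\to1$. We conclude that
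\begin{equation}\label{eq:block}
\text{the spectrum of $M_1-x$ converges in law to $\Sine$, for any real $x=O(t)$.}
\end{equation}

Next let $t^2\le\eta\le K$. Replace $\sqrt t\,W_{ii}$ by a matrix Brownian motion at time $0\le s\le t$. By It\^o's formula, the trace $m$ of the resolvent at the point $i\eta$ has drift $mm'+m''/2$. As long as $m$ stays bounded, this drift is $O(\Im m/\eta)$, and the quadratic variation grows at rate $O(\eta^{-3})$. Hence $m$ stays within $1$ of its initial value outside an event of probability $O(t/\eta)$. By Gronwall's inequality, the stopped process has $\EE\Im m\ll\Im m_{A_i}(i\eta)$.

For $M_2$ take $\eta=t^2$. By \eqref{eq:near}, with high probability $m_{M_2}(it^2)=O(1)$ and $\Im m_{M_2}(it^2)\le t^3/K$. Then $G_2=G_{M_2}(i)$ satisfies
\[
\|G_2\|_2^2\le t^4\|G_{M_2}(it^2)\|_2^2\le t^5/K,\qquad\tr G_2=O(1).
\]
Put $x=t\Re\tr G_2$, which is independent of $M_1$. For $M_1$ take all dyadic $\eta\in[t^2,K]$. With high probability $M_1$ has $O(\eta)$ eigenvalues in $[-\eta,\eta]$ for each of them. So $G_1=G_{M_1}(x+i)$ satisfies $\|G_1\|_1\ll t^2$.

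Condition on such $M_1$ and $M_2$. Put $U=\sqrt t\,W_{21}|G_1|^{1/2}$ and $\Xi=U^TG_2U-x|G_1|$. The entries of $W_{21}$ are independent standard Gaussians, so
\begin{gather*}
\EE\|G_2U\|_2^2=t\|G_2\|_2^2\|G_1\|_1\ll t^8/K,\qquad\|\EE\,\Xi\|\le t\Im\tr G_2\le t^6/K,\\
\EE\|\Xi-\EE\,\Xi\|_2^2\ll t^2\|G_2\|_2^2\|G_1\|_1^2\ll t^{11}/K .
\end{gather*}
All three tend to zero. With the unitary matrix $O=|G_1|G_1^{-1}$, the Schur complement formula reads
\[
(A_0+\sqrt t\,W-i)^{-1}=\begin{pmatrix}0&0\\0&G_2\end{pmatrix}+\begin{pmatrix}|G_1|^{1/2}\\-G_2U\end{pmatrix}(O-\Xi)^{-1}\begin{pmatrix}|G_1|^{1/2}&-U^TG_2\end{pmatrix}.
\]
With high probability this differs from $G_1\oplus0$ by $o(1)$ in norm. As after \eqref{eq:close}, the proposition follows from \eqref{eq:block}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(b)}

Proposition \ref{prop:swap} holds for each fixed $t_0$. By a diagonal argument we can let $t\to\infty$ so slowly that $t^{20}=o(\Gamma)$ and the proposition still holds for a countable dense family of pairs $(\mathcal Z,\phi)$.

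Apply Proposition \ref{prop:local} to $M'$ on $O(K^2)$ discs, where $K=t^{20}$. It shows that $A_0=M'-u$ satisfies the hypothesis of Proposition \ref{prop:dbm} with high probability. Hence the spectrum of $\tilde M-u$ converges in law to $\Sine$.

Consider the Stieltjes transforms
\begin{equation}\label{eq:transforms}
z\mapsto m_M(u+z),\qquad z\mapsto\big(v(p_k)^TG_M(u+z)v(p_l)\big)_{k,l}.
\end{equation}
They are tight at $z=i$ by Proposition \ref{prop:local} and \eqref{eq:adm}, and hence tight for locally uniform convergence. The same is true for $\tilde M$. By Proposition \ref{prop:swap}, $M$ and $\tilde M$ have the same subsequential limit laws for \eqref{eq:transforms}, and so also for the underlying measures in the vague topology. In particular the spectrum of $M-u$ converges in law to $\Sine$. By \eqref{eq:close} so does the spectrum of $H-\lambda$, and Lemma \ref{lem:erg} completes the proof. \qed

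\subsection{Proof of Theorem \ref{thm:main}(c)}

As in \cite{DF}, we compute a variance by means of two independent uniform points $x,x'\in\T$. Let the $p_k$ be the $2r$ points $x+y_l/\sqrt E$ and $x'+y_l/\sqrt E$. Fix $n\ge1$. Let $\psi$ be the unit eigenvector of $\tilde M$ for the $n$-th eigenvalue to the right (or to the left) of $u$, taken with a random sign. We claim that
\begin{equation}\label{eq:clt}
(\psi(p_k))_k\ \text{converges in law to two independent copies of }(\Psi(y_l))_{l\le r}.
\end{equation}

Expand $\psi=\sum_c\alpha_c\chi_c$ in a real orthonormal eigenbasis $\{\chi_c\}$ of $M'$, and let $\epsilon_c$ be independent random signs. We first show that
\begin{equation}\label{eq:flat}
\EE\sum_c\alpha_c^4\to0 .
\end{equation}
Up to $o(1)$ in total variation we may write $u=u_1+u_2$, where $u_1$ and $u_2$ are independent and uniform in $[0,\Gamma]$ and $[0,t]$. Given $M'$ and $u_1$, the matrix $\tilde M-u_1$ is a perturbation of $A_0=M'-u_1$ of strength $t$. By Proposition \ref{prop:local} it satisfies \eqref{eq:hyp} in probability. Let $B=\sum_c\epsilon_c\chi_c\chi_c^T$. Over the signs, $t\tr(G_{A_0}(tz)BG_{A_0}(tz'))$ has mean zero and variance $O(\|G_{A_0}(tz)\|_2^2)=O_\PP(1/t)$. So Proposition \ref{prop:qe} gives $\psi^TB\psi\to0$ in probability. The mean square of $\psi^TB\psi$ over the signs is $\sum\alpha_c^4$, which proves \eqref{eq:flat}.

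The matrix $B$ is orthogonal and commutes with $M'$. So $B\tilde MB$ has the law of $\tilde M$, and $B\psi=\sum\epsilon_c\alpha_c\chi_c$ has the law of $\psi$. Condition on everything except the signs. Then $((B\psi)(p_k))_k$ is a sum of independent centred vectors. Lyapunov's condition holds in probability, since $\EE\sum_c\alpha_c^4\chi_c(p_k)^4\le3\,\EE\sum\alpha_c^4\to0$. The covariances are
\[
v(p_k)^T\Sigma\,v(p_l),\qquad\Sigma=\sum_c\alpha_c^2\chi_c\chi_c^T,
\]
and $\EE\|\Sigma\|_2^2\to0$ by \eqref{eq:flat}. If $p_k$ and $p_l$ are independent, this covariance has mean square $\EE\|\Sigma\|_2^2\to0$. Otherwise $p_l=p_k+y/\sqrt E$ for a fixed $y$, and $v(p_l)=T_yv(p_k)$, where $T_y$ is the translation by $y/\sqrt E$. By \eqref{eq:adm} the covariance is then $\tr(\Sigma T_y)+o(1)$ in probability. Now $\tr(\Sigma T_y)$ is the mean of $\langle T_yB\psi,B\psi\rangle$ over the signs. Proposition \ref{prop:qe}, applied to $\tilde M$ as a perturbation of $A$, shows that $\psi$, and hence $B\psi$, is isotropic in probability. Therefore $\tr(\Sigma T_y)\to J_0(|y|)$ in probability, and the central limit theorem gives \eqref{eq:clt}.

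The matrix $(\psi(p_k)\psi(p_l))_{k,l}$ is the mass that the second measure underlying \eqref{eq:transforms} gives to the $n$-th eigenvalue. The process $\Sine$ is simple and almost surely has no point at zero, so this mass is an almost surely continuous function of the pair of limiting measures. Hence \eqref{eq:clt} holds also for the corresponding eigenvector of $M$. For the same reason, \eqref{eq:close} shows that this eigenvector is within $o(1)$ in $L^2$ of $\pm\varphi_k$, where $\lambda_k$ is the $n$-th eigenvalue of $H$ to the right (or left) of $\lambda$. Since $\lambda_k/E\to1$, replacing $\sqrt E$ by $\sqrt{\lambda_k}$ in the translations changes these functions by $o(1)$ in $L^2$.

Let $I(\varphi_k)$ be the integral in Theorem \ref{thm:main}(c), and let $c=\EE f((\Psi(y_l))_l)$. With a random sign, we have shown that $\EE I(\pm\varphi_k)\to c$ and $\EE I(\pm\varphi_k)^2\to c^2$. So $I(\varphi_k)\to c$ in probability. As $n$ is arbitrary,
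\[
\max_{|\lambda_k-\lambda|\le R}|I(\varphi_k)-c|\to0\quad\text{in probability}
\]
for each fixed $R$, and hence for some $R\to\infty$. We conclude by \eqref{eq:count} and Lemma \ref{lem:mark}, as in Section 4.4. \qed

\appendix
\section{}\label{app}

We prove Lemma \ref{lem:var}. Fix $k$, and let $q(\xi)=(\xi_1+i\xi_2)^k$. For $\Lambda=\LL$ or $\mathcal P$ put
\[
\Theta_\Lambda(w)=\sum_{0\ne\ell\in\Lambda}q(\ell)e^{-w|\ell|^2}.
\]
The lattice $\mathcal P$ is similar to $\LL$, so both satisfy \eqref{eq:pairs}. For an interval $I$ of length one we have the standard mean value bound
\[
\int_I\Big|\sum_\ell a_\ell e^{-iy|\ell|^2}\Big|^2dy\ll\sum_{n\ge0}\Big(\sum_{n\le|\ell|^2<n+1}|a_\ell|\Big)^2 .
\]
Apply it to $\Theta_\Lambda$ and $\Theta_\Lambda'$, and use Sobolev's inequality in the real part of $w$. By \eqref{eq:pairs} we obtain, for $r\gg1/X$ and fixed $C$,
\begin{equation}\label{eq:theta}
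\int_I\ \sup_{r\le x\le Cr}|\Theta_\Lambda(x+iy)|^2\,dy\ll\kappa\,r^{-k-1}.
\end{equation}

Consider the measure $d\nu(y)=(y/X)^{k/2}e^{-y/X}d\mathcal E_k(y)$. With $w=1/X-is$, its Fourier transform is
\[
\hat\nu(s)=\int e^{isy}d\nu(y)=X^{-k/2}\Theta_\LL(w)+\delta_{k0}(1-1/w).
\]
Since $q$ is harmonic, Poisson summation gives a second expression:
\begin{equation}\label{eq:poisson}
|\hat\nu(s)|=2^{-k}X^{-k/2}|w|^{-k-1}\,\Big|\Theta_{\mathcal P}\Big(\frac1{4w}\Big)\Big| .
\end{equation}
We claim that for all $\sigma>0$,
\begin{equation}\label{eq:spec}
\int_{|s|\le\sigma}|\hat\nu(s)|^2ds\ll\kappa X\sigma .
\end{equation}
For $|s|\le2/X$ we have $\Re(1/w)\gg X$, so $\hat\nu(s)=O(1)$ by \eqref{eq:poisson}. For $|s|\ge1$, the first expression and \eqref{eq:theta} give $O(\kappa X)$ on each unit interval. Finally let $\sigma\le|s|\le2\sigma$, where $2/X\le\sigma\le1$. Then $\Re(1/w)\asymp1/(X\sigma^2)$, while $\Im(1/w)$ has size $\asymp1/\sigma$ and derivative of size $\asymp\sigma^{-2}$. By \eqref{eq:poisson} and \eqref{eq:theta}, this range contributes
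\[
\ll X^{-k}\sigma^{-2k-2}\cdot\sigma^2\cdot\sigma^{-1}\cdot\kappa(X\sigma^2)^{k+1}=\kappa X\sigma .
\]
Summing over dyadic ranges proves \eqref{eq:spec}.

By Plancherel's theorem and \eqref{eq:spec}, for $y>0$,
\[
\int_\R\big|\nu((E,E+y])\big|^2dE\ll\int_\R|\hat\nu(s)|^2\min(y^2,s^{-2})\,ds\ll\kappa Xy .
\]
On $[X/2,5X/2]$ the reciprocal of the weight $(y/X)^{k/2}e^{-y/X}$ is $O(1)$, with derivative $O(1/X)$. Integration by parts removes the weight and gives the lemma for $|y|\le X/2$. For $k=0$ and $|y|>X/2$, the lemma follows from Gauss's bound $\mathcal E_0(y)\ll1+|y|^{1/2}$. \qed

\end{document}
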